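\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\cdim}{cdim}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand\MCG{\mathcal{MCG}}
\newcommand\C{\mathcal C}
\renewcommand\O{\mathcal O}
\newcommand\F{\mathbf F}
\newcommand\Z{\mathbf Z}
\newcommand\hyp{\mathbf H}
\newcommand\Haus{\mathcal H}
\newcommand\HX{H\!X}
\newcommand\from{\colon}
\newcommand\inv{{-1}}
\newcommand\bdy{\partial}

\title{Quasi-isometries of surface group extensions \\ and the Poincar\'e radical}
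\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a finitely generated, infinite, irreducible subgroup of the mapping
class group of a closed surface $S$, with extension
$1\to\pi_1S\to\Gamma_H\to H\to1$. Mosher described the quasi-isometries of
$\Gamma_H$ that respect the cosets of $\pi_1S$. We prove that his description
accounts for all quasi-isometries, and that $\Gamma_H$ is quasi-isometrically
rigid, unless $H$ commensurates an infinite mod~2 Poincar\'e duality subgroup.
Exceptions of that kind do occur. No finiteness property beyond finite
generation is needed, so the result applies to the Torelli group of a once
punctured surface of genus at least~3. The proof rests on a general theorem:
a finitely generated group with nonzero mod~2 coarse homology has a largest
commensurated coarse Poincar\'e duality subgroup, and quasi-isometries respect
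the cosets of this subgroup.
\end{abstract}

\section{Introduction}

Fix a closed, oriented surface $S$ of genus at least~2. We allow mapping
classes to reverse orientation, so that $\MCG(S)=\Out(\pi_1S)$, and the
mapping class group of $S$ with a puncture $p$ is $\MCG(S,p)=\Aut(\pi_1S)$.
The preimage in $\MCG(S,p)$ of a finitely generated subgroup $H<\MCG(S)$ is a
\emph{surface group extension}
$$1\to\pi_1S\to\Gamma_H\to H\to1 .$$
Let $\QI(\Gamma_H)$ be its group of quasi-isometries, taken up to bounded
distance. A quasi-isometry is \emph{fiber respecting} if it carries each coset
of $\pi_1S$ to within a uniformly bounded Hausdorff distance of another coset.
Such quasi-isometries form a subgroup $\QI_f(\Gamma_H)$, which Mosher
\cite{Mosher:fiber} computed for all infinite, irreducible~$H$.

The full group $\QI(\Gamma_H)$ has been computed only for special classes
of~$H$. Farb and Mosher treated Schottky groups \cite{FarbMosher}. The case
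$H=\MCG(S)$ is due to Mosher and Whyte \cite{Mosher:Durham}, and is now part of
the rigidity theory of mapping class groups \cite{BKMM,Hamenstadt}. Margolis
treated irreducible groups of type $F_3$ with infinitely many ends
\cite{Margolis:almostnormal}, extending the methods of \cite{MSW}. Dowdall,
Durham, Leininger and Sisto treated lattice Veech groups \cite{DDLS}. In all
of these cases $H$ is finitely presented, and is either infinite ended or the
whole mapping class group.

In this paper we consider an arbitrary finitely generated $H$. Here is a
sample of the results.

\begin{theorem}
\label{TheoremNormal}
Suppose that $S$ has genus at least~3, and that $H$ is an infinite, finitely
generated, normal subgroup of $\MCG(S)$. Then conjugation induces an
isomorphism $\MCG(S,p)\to\QI(\Gamma_H)$. Every finitely generated group
quasi-isometric to $\Gamma_H$ maps with finite kernel onto a subgroup of
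$\MCG(S,p)$ commensurable with $\Gamma_H$.
\end{theorem}

One may take for $H$ the Torelli group, which is finitely generated by
\cite{Johnson}, and then $\Gamma_H$ is the Torelli group of $(S,p)$. In genus
at least~4 one may take the Johnson kernel \cite{CEP}.

To state the general result we recall Mosher's. A subgroup $H$ is
\emph{irreducible} if it preserves no essential multicurve. For $H$ infinite
and irreducible, there is a largest orbifold covering $S\to\O_H$ through which
$H$ descends. Let $\C$ be the commensurator of the image of $H$ in
$\Out(\pi_1\O_H)$, and let $\Gamma_\C$ be the preimage of $\C$ in
$\Aut(\pi_1\O_H)$. The group $\Gamma_\C$ contains and commensurates
$\Gamma_H$, so each of its elements acts by conjugation as a quasi-isometry
of~$\Gamma_H$.

\begin{theorem}[Mosher {\cite[Theorem 5]{Mosher:fiber}}; see also
{\cite[Appendix A]{Margolis:almostnormal}}]
\label{TheoremMosher}
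If $H<\MCG(S)$ is finitely generated, infinite and irreducible, then
$\Gamma_\C\to\QI_f(\Gamma_H)$ is an isomorphism.
\end{theorem}

Throughout the paper coefficients are in $\F=\Z/2$. A group $N$ is a
\emph{coarse PD group} of dimension $n$ if it has type $FP_\infty$ over $\F$
and $H^j(N;\F N)$ is $\F$ for $j=n$ and zero otherwise. This agrees with the
notion of Kapovich and Kleiner \cite{KK}; see \cite{Margolis:coarse}. The
coarse PD groups of dimension~0 are the finite groups. A subgroup of $\MCG(S)$
is coarse PD exactly when it is virtually a Poincar\'e duality group
over~$\F$. A subgroup is \emph{commensurated} if it is commensurable with each
of its conjugates.

\begin{theorem}
\label{TheoremMain}
Let $H<\MCG(S)$ be finitely generated, infinite and irreducible. Suppose that
$H$ has no infinite, commensurated, coarse PD subgroup. Then:
\begin{enumerate}
\item The map $\Gamma_\C\to\QI(\Gamma_H)$ is an isomorphism.
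\item For every finitely generated group $G$ quasi-isometric to $\Gamma_H$
there is a homomorphism $G\to\Gamma_\C$ with finite kernel whose image is
commensurable with~$\Gamma_H$.
\end{enumerate}
\end{theorem}

The hypothesis is often easy to check.

\begin{corollary}
\label{CorollaryExamples}
Let $H<\MCG(S)$ be finitely generated, infinite, irreducible, and not
virtually cyclic. Theorem~\ref{TheoremMain} applies in each of the following
cases.
\begin{enumerate}
\item $H$ has infinitely many ends.
\item $\vcd H\le2$, and $H$ is not virtually a closed surface group.
\item Some reducible subgroup of $H$ is the fundamental group of a closed
aspherical manifold of dimension $\vcd H$.
\item $H$ is isomorphic to a right-angled Artin group.
\item $H$ is normal in $\MCG(S)$.
\end{enumerate}
\end{corollary}

Case (1) is Margolis' rigidity theorem with the hypothesis $F_3$ removed.

The main new ingredient in Theorem~\ref{TheoremMain} does not involve
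surfaces. Let $\HX_*(G)$ denote the coarse homology of $G$, and let $\depth G$
be the least $j$ with $\HX_j(G)\ne0$, or $\infty$ if there is none. Depth is a
quasi-isometry invariant. We shall see that it is finite whenever $G$ has
finite virtual cohomological dimension or finite asymptotic dimension.

\begin{theorem}
\label{TheoremRadical}
Let $G$ be a finitely generated group of finite depth.
\begin{enumerate}
\item There is a commensurated coarse PD subgroup $\Rad G$ which virtually
contains every commensurated coarse PD subgroup of $G$.
\item Either $\Rad G$ has finite index, or its dimension is less than
$\depth G$.
\item For each finitely generated group $G'$ and all $K\ge1$, $C\ge0$ there
exists $D$ such that every $K,C$ quasi-isometry $f\from G'\to G$ satisfies
$$d_\Haus\bigl(f(x\Rad G'),\,f(x)\Rad G\bigr)\le D
\quad\text{for all $x\in G'$.}$$
\end{enumerate}
\end{theorem}

We call $\Rad G$, which is well defined up to commensurability, the
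\emph{Poincar\'e radical}. The hypothesis of Theorem~\ref{TheoremMain} says
that $\Rad H$ is finite. For surface group extensions with arbitrary
monodromy, possibly reducible or noninjective, we obtain:

\begin{corollary}
\label{CorollaryFibers}
Let $1\to\pi_1S\to\Gamma\to Q\to1$ be exact, with $Q$ finitely generated and
of finite depth. Then $\Rad\Gamma$ is the preimage of $\Rad Q$. In particular,
if $\Rad Q$ is finite then every $K,C$ quasi-isometry of $\Gamma$ is fiber
respecting, with a Hausdorff constant depending only on $\Gamma$, $K$ and $C$.
\end{corollary}

The hypothesis on $H$ in Theorem~\ref{TheoremMain} cannot be dropped. If $H$
is generated by a pseudo-Anosov class then $\Gamma_H$ is a uniform lattice
acting on $\hyp^3$, and both conclusions fail. In
Proposition~\ref{PropExamples} we show that conclusion~(1) can also fail when
$H$ is virtually a surface group, and when $\Rad H$ is virtually a surface
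group of infinite index in~$H$. We do not decide whether conclusion~(2) holds
for all irreducible $H$ that are not virtually cyclic. For surface groups $H$
this would imply that no surface bundle over a surface is a hyperbolic
4-manifold, which is an open problem; see \cite{DDLRS}.

The idea that homology classes of a bundle are saturated by its fibers comes
from Whyte \cite{Mosher:Durham,Whyte}, and a related approach of Kleiner is
mentioned in \cite{Mosher:Durham}. Whyte works with top dimensional cycles in a
uniformly contractible model of the base, and assumes that they separate
points. Our argument differs in three ways. First, having no such model, we
work with compactly supported cocycles on Rips complexes, and show that they
slide along the fibers (Proposition~\ref{PropSliding}). Second, we use the
lowest nonzero degree, where the stabilizer of a suitable class has smaller
depth unless the group is coarse PD (Proposition~\ref{PropStabilizer}). This
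step adapts to stabilizers a recognition theorem for Poincar\'e duality groups
due to Farrell \cite{Farrell} and extended by Margolis \cite{Margolis:coarse};
the latter paper also announces work in progress on rigidity of commensurated
subgroups. Third, the stabilizer is itself saturated by fibers, so the process
can be repeated inside it. The resulting descent on depth replaces the
separation hypothesis.

\section{Preliminaries}

\paragraph{Coarse language.} Finitely generated groups carry left invariant
word metrics. A \emph{space} is a subset of such a group with the restricted
metric, and this convention applies to subgroups in particular. We write
$B(x,R)$ for the closed ball and $d_\Haus$ for Hausdorff distance. A
\emph{coarse equivalence} is a map with coarsely dense image which distorts
distances, above and below, by proper functions. The restricted metric on a
finitely generated subgroup is coarsely equivalent to its own word metric.

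A subset $U$ of a group is \emph{coarsely contained} in a subset $V$ if
$U\subset VE$ for some finite set $E$. It is \emph{coarsely connected} if, for
some $c$, any two of its points are joined by a sequence in $U$ with steps of
length at most $c$. A subgroup $A$ is \emph{virtually contained} in a subgroup
$B$ if $A\cap B$ has finite index in $A$. The following facts are standard.

\begin{lemma}
\label{LemmaSubgroups}
Let $A,B,N$ be subgroups of a finitely generated group.
\begin{enumerate}
\item A set coarsely contained in $A$ and in $B$ is coarsely contained in
$A\cap B$. In particular, $A$ is coarsely contained in $B$ if and only if it
is virtually contained in $B$.
\item A coarsely connected set which is coarsely contained in $A$ is coarsely
contained in a finitely generated subgroup of $A$.
\item If $N$ is commensurated then $d_\Haus(xN,yN)$ is bounded in terms of
$d(x,y)$.
\end{enumerate}
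\end{lemma}

\begin{proof}
For (1), a nonempty intersection $Ae\cap Be'$ is a coset of $A\cap B$. For
(2), project the set to $A$ and adjoin the identity. The result is connected by
steps of some length $c$, so it lies in the subgroup generated by
$A\cap B(1,c)$. For (3), translate $x$ to the identity and write
$yN=(yNy^\inv)y$.
\end{proof}

\paragraph{Coarse homology.} A \emph{$j$-simplex} of a space $X$ is an element
of $X^{j+1}$. The simplices form a basis of an augmented chain complex
$C_*(X)$ over $\F$, which is acyclic by coning. Those of diameter at most $r$
span a subcomplex $C^r_*(X)$, and we call $r$ its \emph{scale}. Let $C^*_r(X)$
be the complex of \emph{finitely supported} cochains at scale $r$, and let
$H^*_r(X)$ be its cohomology. For $s\ge r$ there is a restriction map
$C^*_s(X)\to C^*_r(X)$, written $a\mapsto a|_r$. A cochain is \emph{supported
in} a subset if it vanishes on every simplex with a vertex outside that subset.

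The dual of $C^*_r(X)$ is the complex of possibly infinite chains at scale
$r$, whose homology is therefore dual to $H^*_r(X)$. The \emph{coarse homology}
of $X$ is the direct limit
$$\HX_j(X)=\varinjlim_r H^j_r(X)^* .$$
Maps at bounded distance from each other are chain homotopic by the usual prism
operator, so $\HX_*$ and depth are invariant under coarse equivalence.

\begin{lemma}
\label{LemmaProZero}
If $\HX_j(X)=0$ then for each $r$ there exists $s\ge r$ such that
$H^j_s(X)\to H^j_r(X)$ is zero.
\end{lemma}

\begin{proof}
Let $I_s$ be the image of this map, for integers $s\ge r$. By hypothesis the
compact group $H^j_r(X)^*$ is the increasing union of the closed subgroups
$I_s^\perp$. By Baire's theorem one of these is open, and so has finite index.
Hence the union stabilizes, and some $I_s$ is zero.
\end{proof}

For a group $G$, let $\F^G$ be the module of all functions $G\to\F$. Then
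$\F^G\otimes_GC^r_*(G)$ is the complex of infinite chains at scale $r$, and so
$\HX_j(G)=H_j(G;\F^G)$. When $G$ has type $FP_\infty$, computing with a free
resolution of finite type shows that this is the dual of $H^j(G;\F G)$. Thus
$G$ is coarse PD of dimension $n$ if and only if it has type $FP_\infty$ and
$\HX_*(G)$ is a single copy of $\F$ in degree $n$. In that case $\depth G=n$,
and $G$ is finitely generated.

We use Brown's criterion \cite[Theorem 2.2]{Brown}, which is valid over any
coefficient ring, in this form: $G$ has type $FP_\infty$ over $\F$ if and only
if for all $j,t$ there exists $t'$ such that each finite reduced cycle in
$C^t_j(G)$ bounds in $C^{t'}_*(G)$. This condition makes sense for any space
and is invariant under coarse equivalence.

\paragraph{Controlled maps and dimension.} A linear map defined on chains or
cochains of a fixed scale is \emph{controlled} if, in each degree, it takes
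each basis element to an element supported within uniformly bounded distance of
it. Controlled maps extend to infinite sums and have controlled transposes. A
map is controlled if it is equivariant under a group of translations with
finitely many orbits of basis elements in each degree.

Any controlled, augmentation preserving chain map
$\phi\from C^r_*(X)\to C_*(X)$ is homotopic to the inclusion by a controlled
homotopy $h$. Indeed, one defines $h\sigma$ inductively as the cone from the
first vertex of $\sigma$ over the reduced cycle
$\sigma+\phi\sigma+h\bdy\sigma$.

We write $\cdim X\le d$ if for every $r$ there is such a map $\phi$ which
vanishes in degrees greater than $d$. This implies that $\HX_j(X)=0$ for
$j>d$. The condition is invariant under coarse equivalence, and it holds in the
following two cases.

If $\vcd G\le d$, pass to a torsion free subgroup of finite index, and factor
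an equivariant $\phi$ through a projective resolution of length $d$. If $G$ has
asymptotic dimension at most $d$, choose a uniformly bounded partition such
that each set of diameter at most $r$ meets at most $d+1$ pieces. Order the
pieces and mark a point in each. Let $\phi\sigma$ be the increasing tuple of
marked points when the vertices of $\sigma$ lie in distinct pieces, and zero
otherwise.

\begin{lemma}
\label{LemmaDepth}
If $T$ is a subgroup of a finitely generated group and $\cdim T\le d$, then
$\depth T\le d$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{LemmaProZero} there are scales
$r_{-1}\le r_0\le\dots\le r_d$ such that $H^i_{r_i}(T)\to H^i_{r_{i-1}}(T)$ is
zero for $0\le i\le d$. Choose $\phi\from C^{r_d}_*(T)\to C^s_*(T)$ as in the
definition of $\cdim$, and let $\phi^i$ be the transpose of $\phi_i$. Starting
from $h^{d+1}=0$, we construct by descending induction controlled maps
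$h^i\from C^i_s(T)\to C^{i-1}_{r_{i-1}}(T)$ with
$$\delta h^i=(\phi^i+h^{i+1}\delta)|_{r_{i-1}} .$$
Given $h^{i+1}$, the map $\phi^i+h^{i+1}\delta$ takes each basis element to a
cocycle at scale $r_i$, which becomes a coboundary at scale $r_{i-1}$. After
translating the first vertex of the basis element to the identity, only
finitely many cocycles arise, because the map is controlled and $\F$ is finite.
We may therefore choose their primitives so that $h^i$ is controlled.

For $i=0$ the equation reads $\phi^0=h^1\delta$. Transposing, $\phi_0$ takes
each vertex to the boundary of a finite chain. This is impossible, since $\phi$
preserves augmentation.
\end{proof}

In particular every subgroup of $\MCG(S)$ has finite depth.

\section{The subgroup $\Rad G$}

\paragraph{Sliding cocycles along cosets.} The essential point in the next
proposition is that the constants do not depend on the set $Y$.

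\begin{proposition}
\label{PropSliding}
Let $N$ be a commensurated coarse PD subgroup of a finitely generated group
$G$. For all $k,r$ there exists $s\ge r$, and then for each $R$ there exists
$R'$, with the following property. Let $Y\subset G$ be any union of left cosets
of $N$, let $y\in Y$, and let $a\in C^k_s(Y)$ be a cocycle supported in
$B(y,R)$. Then for every $y'\in yN$, the cocycle $a|_r$ is cohomologous in
$C^*_r(Y)$ to a cocycle supported in $B(y',R')$.
\end{proposition}

\begin{proof}
Define the \emph{shadow} of a simplex $\sigma=(x_0,\dots,x_j)$ to be the set
$\bar\sigma=x_0N\cup\dots\cup x_jN$. Let $\Delta$ be the collection of shadows
of simplices of $G$ of diameter at most $r$. It consists of finitely many
$G$-orbits. Since $N$ is commensurated, $NB(1,r)N$ is a finite union of left
cosets, and so each point of $G$ lies in only finitely many members of
$\Delta$. Let $W_*(Y)$ be the subcomplex of $C_*(Y)$ spanned by the simplices,
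of any diameter, whose shadows belong to $\Delta$. It contains $C^r_*(Y)$.

We first extend cocycles to $W_*(Y)$. Up to translation the members of $\Delta$
are finitely many sets, each at finite Hausdorff distance from $N$, so they
satisfy Brown's criterion with uniform constants. The group $G$ acts freely on
simplices. By induction on degree, working on orbit representatives, we obtain
a scale $s\ge r$ and an equivariant chain map
$$\psi\from W_j(G)\to C^s_j(G),\qquad j\le k+1,$$
which is the identity on vertices and satisfies
$\psi\sigma\in C_*(\bar\sigma)$. Coning gives an equivariant homotopy $h$
between $\psi$ and the inclusion, with $h\sigma\in C_*(\bar\sigma)$. Both maps
are controlled on $C^r_*(G)$. Enlarge $s$ so that
$h(C^r_j(G))\subset C^s_{j+1}(G)$ for $j\le k$. This fixes $s$, independently
of $Y$ and $R$.

Now let $Y,y,a$ be given, and translate so that $y=1$. Since $Y$ is a union of
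cosets, $\psi$ and $h$ take chains in $Y$ to chains in $Y$. Hence
$b=a\circ\psi$ is a cocycle on $W_*(Y)$, possibly with infinite support, and
$$a|_r+b|_r=\delta\bigl((a\circ h)|_r\bigr)\quad\text{in $C^k_r(Y)$.}$$
Moreover $b|_r$ is supported in $B(1,R+c)$, where $c$ depends only on $\psi$
and $r$.

We next place $b$ in a complex with finite cohomology. Let $\Omega$ consist of
the members of $\Delta$ which are contained in $Y$ and meet $B(1,R)$. It is a
subset of a finite set that does not depend on $Y$ or $a$. The simplices of
$W_*(Y)$ whose shadows miss $B(1,R)$ span a subcomplex, on which $b$ vanishes.
Let $V_*$ be the quotient by this subcomplex. Its basis is the set of all
simplices with shadow in $\Omega$, and it depends only on $\Omega$.

Choose a point in each coset of $N$, and consider the map which sends each
element of $Y$ to the chosen point in its coset. This map preserves shadows of
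simplices, as does the prism homotopy from it to the identity, so both descend
to $V_*$. The induced chain map has finite rank in each degree. Therefore each
$H_q(V_*)$ is finite.

Some finite index subgroup $L<N$ preserves each of the finitely many cosets
which occur in members of $\Omega$. Then $V_*$ is a complex of free
$\F L$-modules. After shrinking $L$ we may assume that it acts trivially on
$H_q(V_*)$ for $q\le k$. Put $M^*=\Hom_L(V_*,\F L)$. Each group
$H^p(L;\F L)\cong H^p(N;\F N)$ is finite, so the spectral sequence
$$\Ext^p_{\F L}\bigl(H_q(V_*),\F L\bigr)\Longrightarrow H^{p+q}(M^*)$$
shows that $H^k(M^*)$ is finite.

Concretely, $M^*$ is the complex of cochains on $V_*$ whose support meets each
$L$-orbit of simplices in a finite set, and $L$ acts on it by translation. We
have $b\in M^k$, because $b(\ell\sigma)=a(\ell\,\psi\sigma)$ is nonzero for
only finitely many $\ell\in L$. Also, $L$ has finite index in the stabilizer of
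each coset that it preserves. Thus in each degree the simplices of diameter at
most $r$ with shadow in $\Omega$ form finitely many $L$-orbits, and restriction
to scale $r$ is a cochain map $M^*\to C^*_r(Y)$.

Let $L_0<L$ be the kernel of the action on $H^k(M^*)$. For $\ell\in L_0$, the
cocycle $(\ell b)|_r$ is cohomologous in $C^*_r(Y)$ to $b|_r$, and hence to
$a|_r$. It is supported in $B(\ell,R+c)$. The subgroup $L_0$ has finite index
in $N$, and it can be chosen to depend only on $\Omega$, for which there are
finitely many possibilities. So every $y'\in N$ is uniformly close to some
$\ell\in L_0$.
\end{proof}

\paragraph{Stabilizers in the lowest degree.} A group $A$ acts by translation
on each $H^k_r(A)$. When $k=\depth A$, a class fixed by a subgroup can serve as
a Thom class for that subgroup.

\begin{proposition}
\label{PropStabilizer}
Let $A$ be a finitely generated group of finite depth $k$. There is a scale
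$\rho$ such that, for each $s\ge\rho$, the image of $H^k_s(A)\to H^k_\rho(A)$
contains a class $\alpha$ with the following properties.
\begin{enumerate}
\item Every subgroup $T<A$ fixing $\alpha$ has depth at most $k$.
\item If such a subgroup $T$ has depth $k$, then $T$ has finite index in $A$,
and $A$ is coarse PD.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a possibly infinite $k$-cycle $z$ which is nonzero in $\HX_k(A)$. Let
$r$ be a scale at which $z$ is defined and at which $A$ is connected. Choose
scales
$$r=r_{-1}\le r_0\le\dots\le r_k=\rho$$
such that $H^i_{r_i}(A)\to H^i_{r_{i-1}}(A)$ is zero for $0\le i<k$. For each
$s\ge\rho$ the cycle $z$ is a nonzero functional on $H^k_s(A)$. We may
therefore choose $\alpha=[a]\in H^k_\rho(A)$ in the image of $H^k_s(A)$ with
$\langle a,z\rangle=1$.

Let $T$ fix $\alpha$. We construct $T$-equivariant maps
$$\theta_j\from C_j(T)\to C^{k-j}_{r_{k-j}}(A),\qquad
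\theta_0(t)=ta,\qquad\delta\theta_j=(\theta_{j-1}\bdy)|_{r_{k-j}},$$
by induction on $j\le k+1$, using orbit representatives of simplices. For
$j=1$, the cochain $\theta_0\bdy(t_0,t_1)=t_0a+t_1a$ is a coboundary because
$T$ fixes $\alpha$. For $j\ge2$, the cochain $\theta_{j-1}\bdy\sigma$ is a
cocycle of degree less than $k$, so it becomes a coboundary at the next smaller
scale. For $j=k+1$ the conclusion is that $\theta_k\bdy=0$. Restrict all these
maps to scale $r$, and put $\theta_j=0$ for $j>k$.

Let $\kappa\from C^i_r(A)\to C^r_{k-i}(A)$ be the cap product with $z$,
$$\kappa(b)=\sum z(x_0,\dots,x_k)\,b(x_0,\dots,x_i)\cdot(x_i,\dots,x_k).$$
It is controlled. It satisfies $\bdy\kappa=\kappa\delta$ for $i<k$, and for
$i=k$ the augmentation of $\kappa(b)$ is $\langle b,z\rangle$. Let
$\pi\from A\to T$ be a closest point projection. Since
$\langle ta,z\rangle=1$ for all $t\in T$, the composition
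$$\phi=\pi\kappa\theta\from C_*(T)\to C_*(T)$$
is an augmentation preserving chain map. It vanishes above degree $k$, and it
is controlled at each scale. Thus $\cdim T\le k$, and (1) follows from
Lemma~\ref{LemmaDepth}.

Suppose that $\depth T=k$, and let $w$ be a cycle representing a nonzero class
in $\HX_k(T)$. Then $\theta_kw$ is a function $A\to\F$ supported in a bounded
neighborhood of $T$. Its coboundary at scale $r$ vanishes, so it is constant.
It is not zero, because $w$ is homologous to $\pi\kappa\theta_kw$. Hence it is
identically~1, and $T$ has finite index in $A$. Also
$[w]=[\pi\kappa(1)]=[\pi z]$ is independent of $w$, so $\HX_k(T)=\F$. The
other coarse homology groups vanish, since $\cdim T\le k=\depth T$.

It remains to verify Brown's criterion. The map $\pi$ now moves points a
bounded distance, so $\phi$ takes all of $C_*(T)$ into a single complex
$C^{r'}_*(T)$. Let $u$ be a finite reduced cycle in $C^t_j(T)$, and write
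$u=\bdy v$ in $C_*(T)$. If $h$ is a controlled homotopy on $C^t_*(T)$ between
$\phi$ and the inclusion, then $u=\bdy(\phi v+hu)$. The scale of $\phi v+hu$ is
bounded in terms of $j$ and $t$. Therefore $T$ is coarse PD, and so is $A$.
\end{proof}

\paragraph{Sliding sets.} Let $G$ be finitely generated. Call a subset
$U\subset G$ a \emph{sliding set} if:
\begin{enumerate}
\item[(a)] $U$ is coarsely connected.
\item[(b)] For each $g\in G$, the set $gU$ is coarsely contained in $U$.
\item[(c)] For each subgroup $A$ coarsely containing $U$ and for all $k,r$,
there exists $s\ge r$ such that the stabilizer in $A$ of each class in the
image of $H^k_s(A)\to H^k_r(A)$ coarsely contains $U$.
\end{enumerate}
The union of two sliding sets is a sliding set.

Given a second finitely generated group $G'$, a \emph{$K,C$ pair} $(f,\bar f)$
consists of $K,C$ quasi-isometries $f\from G'\to G$ and $\bar f\from G\to G'$
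whose two compositions are within distance $C$ of the identity. Every
quasi-isometry belongs to such a pair, with constants depending only on its
own.

\begin{lemma}
\label{LemmaSlidingSet}
Let $N$ be a commensurated coarse PD subgroup of $G'$, and let $U$ be the union
of the sets $f(\bar f(1)N)$ over all $K,C$ pairs. Then $U$ is a sliding set,
and each $K,C$ pair satisfies
$$f(\bar f(g)N)\subset gU\quad\text{for all $g\in G$.}$$
\end{lemma}

\begin{proof}
If $(f,\bar f)$ is a $K,C$ pair then so is $(gf,\bar fg^\inv)$, where $g$
denotes left translation. Applying this with $g^\inv$ gives the displayed
inclusion. Each set $f(\bar f(1)N)$ passes within $C$ of the identity, and
these sets are uniformly coarsely connected because $N$ is finitely generated.
This proves (a). The set $gU$ is the union of the sets $f(\bar f(g)N)$, and by
Lemma~\ref{LemmaSubgroups}(3) the Hausdorff distance from $f(\bar f(g)N)$ to
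$f(\bar f(1)N)$ is bounded independently of the pair. This proves (b).

To prove (c), suppose that $U\subset AE$ with $E$ finite, and fix a $K,C$ pair.
None of the constants below will depend on the pair. Put $Y=\bar f(A)N$. Then
$f(Y)\subset AU\subset AE$, so there is a map $q\from Y\to A$ at bounded
distance from $f$. The map $\bar f$ takes $A$ into $Y$, and $q\bar f$ is at
bounded distance from the identity of $A$.

Given $k,r$, put $r_1=Kr+C$, and let $s_1$ be the scale provided by
Proposition~\ref{PropSliding} for $N<G'$ and $k,r_1$. Choose $s$ so large that
$q$ takes $C^{s_1}_*(Y)$ into $C^s_*(A)$, and that the prism homotopy between
$q\bar f$ and the identity takes $C^r_*(A)$ into $C^s_*(A)$.

Let $a\in C^k_s(A)$ be a cocycle and let $\alpha=[a|_r]$. The cocycle
$q^*a\in C^k_{s_1}(Y)$ is supported in $B(\bar f(1),R)$, for some $R$ depending
on $a$. For any $y'\in\bar f(1)N$, it is cohomologous at scale $r_1$ to a
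cocycle $b$ supported in $B(y',R')$. Then $\bar f^*b$ represents $\alpha$, and
it is supported in $B(q(y'),R'')$ for some $R''$ independent of $y'$.

Thus $q(y')^\inv\alpha$ belongs to the finite set of classes in $H^k_r(A)$
which have a representative supported in $B(1,R'')$. It follows that $q(y')$
lies in one of finitely many right cosets of the stabilizer of $\alpha$, and
the list of these cosets depends neither on $y'$ nor on the pair. Every point
of $U$ has the form $f(y')$, and so is uniformly close to some such $q(y')$.
\end{proof}

\begin{proposition}
\label{PropHull}
Let $G$ be finitely generated and of finite depth. Each sliding set
$U\subset G$ is coarsely contained in a commensurated coarse PD subgroup $P$
such that:
\begin{enumerate}
\item Every infinite index subgroup of $P$ has depth less than $\depth P$.
\item Either $P=G$ or $\depth P<\depth G$.
\end{enumerate}
\end{proposition}

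\begin{proof}
Let $\mathcal A$ be the collection of finitely generated subgroups that
coarsely contain $U$. It contains $G$. It is closed under conjugation: if
$A\in\mathcal A$ then by (b) we have $g^\inv U\subset AE$ for some finite $E$,
and so $U\subset(gAg^\inv)gE$. Choose $P\in\mathcal A$ of least depth $k$,
taking $P=G$ if possible. Then (2) holds.

Apply Proposition~\ref{PropStabilizer} to $P$, using the scale $s$ that (c)
provides for $k,\rho$. We obtain a class $\alpha$ whose stabilizer $T<P$
coarsely contains $U$. Let $A\in\mathcal A$. By (a) and
Lemma~\ref{LemmaSubgroups}, the group $T\cap A$ has a subgroup
$T'\in\mathcal A$. Its depth is at most $k$ because it fixes $\alpha$, and at
least $k$ by the choice of $P$. Hence $P$ is coarse PD and $T'$ has finite
index in $P$.

This shows that $P$ is virtually contained in every member of $\mathcal A$, in
particular in each of its own conjugates. So $P$ is commensurated. It also
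shows that $T$ has finite index in $P$. If $B<P$ has infinite index then
$\depth B=\depth(B\cap T)<k$, by Proposition~\ref{PropStabilizer} again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremRadical}]
Lemma~\ref{LemmaSlidingSet} with $G'=G$ shows that each commensurated coarse PD
subgroup of $G$ lies in a sliding set. By Proposition~\ref{PropHull} its depth
is at most $\depth G$. The trivial group is one such subgroup, so we may choose
one, say $N_0$, of greatest depth.

Let $N_1$ be any commensurated coarse PD subgroup. Apply
Proposition~\ref{PropHull} to a sliding set containing $N_0\cup N_1$. The
resulting group $P$ virtually contains $N_0$ and $N_1$. Since
$\depth P\le\depth N_0=\depth(N_0\cap P)$, the subgroup $N_0\cap P$ has finite
index in $P$. Thus $N_0$ is commensurable with $P$ and virtually contains
$N_1$. Setting $\Rad G=N_0$ proves (1) and (2).

For (3), we may assume that $G'$ is quasi-isometric to $G$, so that it too has
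finite depth. Enlarge the constants so that each $f$ under consideration
belongs to a $K,C$ pair. Form the sliding set $U$ of
Lemma~\ref{LemmaSlidingSet} with $N=\Rad G'$. By Proposition~\ref{PropHull} and
(1), it is coarsely contained in $\Rad G$. The inclusion in
Lemma~\ref{LemmaSlidingSet} with $g=f(x)$, together with
Lemma~\ref{LemmaSubgroups}(3), now shows that $f(x\Rad G')$ lies in a uniform
neighborhood of $f(x)\Rad G$. By symmetry, $\bar f(f(x)\Rad G)$ lies in a
uniform neighborhood of $x\Rad G'$. Applying $f$ gives the opposite inclusion.
\end{proof}

\paragraph{Top dimensional subgroups.} The next lemma is a form of Whyte's
observation about supports of top dimensional cycles. We use it to recognize
groups with finite radical.

\begin{lemma}
\label{LemmaTop}
Let $G$ be finitely generated with $\cdim G\le k$, and let $L<G$ satisfy
$\HX_k(L)\ne0$. Then $\Rad G$ is virtually contained in $L$.
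\end{lemma}

\begin{proof}
Let $z$ be a cycle at scale $r$ which is nonzero in $\HX_k(L)$. Suppose that
$z=\bdy w$ at some scale in $G$. Choose $\phi$ at that scale as in the
definition of $\cdim$, with controlled homotopy $h$. Then
$\phi z=\bdy\phi w=0$, so $z=\bdy hz$. The chain $hz$ is supported in a bounded
neighborhood of $L$, and projecting it to $L$ gives a contradiction.

So $z$ is nonzero in $\HX_k(G)$. At the scale $s$ given by
Proposition~\ref{PropSliding} for $N=\Rad G$, there is therefore a cocycle $a$
with $\langle a,z\rangle=1$. For each $y'\in\Rad G$ the class of $a|_r$ has a
representative supported in $B(y',R')$, with $R'$ independent of $y'$. This
ball must meet $L$.
\end{proof}

\section{The group $\QI(\Gamma_H)$}

\paragraph{The radical of an extension.} From now on $N=\pi_1S$.

\begin{proof}[Proof of Corollary~\ref{CorollaryFibers}]
The module $\F^\Gamma$ is coinduced as an $N$-module. By Poincar\'e duality,
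$H_q(N;\F^\Gamma)$ vanishes for $q\ne2$ and equals $\F^Q$ for $q=2$. The latter
identification is $Q$-equivariant, since automorphisms of $N$ preserve the
mod~2 fundamental class. The Hochschild--Serre spectral sequence gives
$$\HX_j(\Gamma)\cong\HX_{j-2}(Q).$$
In particular $\Gamma$ has finite depth. Since $N$ has type $FP_\infty$, the
group $\Gamma$ has type $FP_\infty$ if and only if $Q$ does
\cite[Proposition 2.7]{Bieri}. These remarks apply equally to every subgroup of
$Q$, which is therefore coarse PD if and only if its preimage is.

It follows that the preimage of $\Rad Q$ is a commensurated coarse PD subgroup,
and so is virtually contained in $\Rad\Gamma$. In particular $\Rad\Gamma$ has
finite index in $N\cdot\Rad\Gamma$. The image of the latter group in $Q$ is
then commensurated and coarse PD, and so is virtually contained in $\Rad Q$.
This proves the first assertion. The second follows from
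Theorem~\ref{TheoremRadical}(3).
\end{proof}

\paragraph{Computation of $\QI(\Gamma_H)$.} Let $H$ be as in
Theorem~\ref{TheoremMain}. It has finite depth and finite radical, so
Corollary~\ref{CorollaryFibers} gives $\QI(\Gamma_H)=\QI_f(\Gamma_H)$.
Together with Theorem~\ref{TheoremMosher}, this proves
Theorem~\ref{TheoremMain}(1).

We identify $\QI(\Gamma_H)$ with $\Gamma_\C$. Left translation by
$x\in\Gamma_H$ is at bounded distance from conjugation by $x$, so its class is
$x$. The quantitative statement that we need for rigidity is the following.

\begin{lemma}
\label{LemmaFinite}
For given $K,C$, the classes of the $K,C$ quasi-isometries $\Phi$ of $\Gamma_H$
with $\Phi(1)=1$ form a finite subset $E\subset\Gamma_\C$.
\end{lemma}

\begin{proof}
Realize $\Pi=\pi_1\O_H$ as a discrete cocompact group of isometries of
$\hyp^2$, containing $N$ with finite index, and fix $o\in\hyp^2$. The group
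$\Aut(\Pi)$ acts faithfully on the circle at infinity. By
Corollary~\ref{CorollaryFibers}, $d_\Haus(\Phi(N),N)$ is bounded independently
of $\Phi$. So $\Phi$ induces a coarse equivalence of $N$ with uniform control,
and hence a quasi-isometry $\Psi$ of $\hyp^2$ with uniform constants which
moves $o$ a uniformly bounded distance. If $\eta\in\Gamma_\C<\Aut(\Pi)$ is the
class of $\Phi$, then $\Psi$ has the same boundary values as $\eta$.

For $\gamma\in\Pi$, the maps $\eta(\gamma)\circ\Psi$ and $\Psi\circ\gamma$ are
uniform quasi-isometries with the same boundary values, so they are uniformly
close. Thus $d(o,\eta(\gamma)o)$ is bounded in terms of $\gamma,K,C$. Letting
$\gamma$ run over a finite generating set leaves finitely many possibilities
for $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremMain}(2)]
Let $f\from G\to\Gamma_H$ be a quasi-isometry with coarse inverse $\bar f$,
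chosen so that $\bar f(1)=1$. The maps $\Phi_g(x)=f(g\bar f(x))$, for $g\in G$,
are quasi-isometries with common constants $K,C$, and $\lambda(g)=[\Phi_g]$
defines a homomorphism $\lambda\from G\to\Gamma_\C$. Since $f(g)^\inv\Phi_g$
fixes the identity, Lemma~\ref{LemmaFinite} gives
$$\lambda(g)\in f(g)E\quad\text{for all $g\in G$.}$$
Hence $\lambda(G)\subset\Gamma_HE$, so $G_0=\lambda^\inv(\Gamma_H)$ has finite
index in $G$. On $G_0$ the homomorphism $\lambda$ is at bounded distance from
$f$. It is therefore a quasi-isometry $G_0\to\Gamma_H$, and so has finite
kernel and finite index image.
\end{proof}

\paragraph{Subgroups with finite radical.} We use standard facts from
\cite{Ivanov}. An infinite irreducible subgroup of $\MCG(S)$ contains a
pseudo-Anosov class, and its infinite normal subgroups are irreducible. The
commensurator of a cyclic pseudo-Anosov subgroup is virtually cyclic. Any other
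element of infinite order has a nonempty canonical reduction system, which it
shares with its nontrivial powers.

\begin{proof}[Proof of Corollary~\ref{CorollaryExamples}]
In each case we must show that $\Rad H$ is finite.

(1) The coboundaries of the characteristic functions of almost invariant sets
span an infinite dimensional subspace of each $H^1_r(H)$, for $r\ge1$, and
restriction identifies these subspaces. So $\HX_1(H)$ is infinite dimensional.
Thus $H$ is not coarse PD and has depth at most~1. By
Theorem~\ref{TheoremRadical}(2), its radical has dimension~0.

(2) A coarse PD group of dimension~1 has two ends, and one of dimension~2 is
virtually a closed surface group \cite{Bowditch}. Since $\depth H\le2$, the
group $H$ is not coarse PD, and $\Rad H$ is finite or two ended. In the latter
case $H$ commensurates an infinite cyclic subgroup. Then $H$ is virtually
cyclic or preserves a canonical reduction system, contrary to hypothesis.

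(3) Let $L$ be the reducible subgroup. It virtually fixes an essential curve
$c$. Applying Lemma~\ref{LemmaTop} to the conjugates of $L$, we see that
$\Rad H$ virtually fixes $h(c)$ for each $h\in H$. If $h$ is a high power of a
pseudo-Anosov class then $c$ and $h(c)$ fill $S$, and so their common
stabilizer is finite.

(4) If $H$ is free, use (1). Otherwise $H$ contains a free abelian group of
rank $\vcd H\ge2$. Such a subgroup is reducible, and (3) applies.

(5) If $S$ has genus $g$ then $\vcd\MCG(S)=4g-5$ \cite{Harer}. The Mess
subgroups are reducible, and are fundamental groups of closed aspherical
manifolds of that dimension; see \cite{Mosher:Durham}. So $\Rad\MCG(S)$ is
finite by (3). Automorphisms of $H$ preserve the commensurability class of
$\Rad H$. Therefore $\Rad H$ is commensurated in $\MCG(S)$, and so it is
finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremNormal}]
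The group $H$ is irreducible and not virtually cyclic, so
Corollary~\ref{CorollaryExamples}(5) applies. It remains to identify
$\Gamma_\C$. By \cite[Section 3]{Mosher:fiber}, as a group of homeomorphisms of
the circle $\pi_1\O_H$ is the intersection of groups $\pi_1\O_h$ naturally
associated to the pseudo-Anosov classes $h\in H$. Since $H$ is normal,
$\MCG(S,p)$ normalizes this intersection, which means that every element of
$\MCG(S)$ descends to $\O_H$. In genus at least~3 this forces $\O_H=S$, as in
the derivation of \cite[Theorem 1]{Mosher:fiber}. Hence $\C=\MCG(S)$ and
$\Gamma_\C=\MCG(S,p)$.
\end{proof}

\paragraph{Quasi-isometries that do not respect fibers.} The examples below are
a group theoretic version of the doubly fibered surfaces of Atiyah and Kodaira.

\begin{proposition}
\label{PropExamples}
For a suitable $S$ there are finitely generated irreducible subgroups
$P<H<\MCG(S)$, with $P=\Rad H$ virtually a closed hyperbolic surface group and
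of infinite index in $H$, such that each of $\Gamma_P$ and $\Gamma_H$ has an
automorphism which is not fiber respecting.
\end{proposition}

\begin{proof}
Let $\Sigma$ be a closed oriented surface of genus at least~2 with two marked
points $x,y$. Let $B$ be its group of orientation preserving mapping classes
fixing both points. Forgetting $y$ maps $B$ onto the orientation preserving
group $\MCG^+(\Sigma,x)$, with kernel $K_y\cong\pi_1(\Sigma-x,y)$. Define $K_x$
symmetrically. A half twist $\tau$ exchanging $x$ and $y$ normalizes $B$ and
exchanges $K_x$ with $K_y$. Its square lies in $K_x\cap K_y$ and is represented
in $K_y$ by a loop around $x$.

Let $J$ be the normal closure of $\tau^4$ in $K_y$. Since $B$ preserves the
conjugacy class in $K_y$ of the loop around $x$, the group $J$ is also the
normal closure of $\tau^4$ in $B$. So $\tau$ normalizes $J$ and acts on $B/J$.

The group $\Pi=K_y/J$ is the fundamental group of the orbifold $\Sigma$ with a
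cone point of order~2 at $x$. It is centerless, and
$\MCG^+(\Sigma,x)\to\Out(\Pi)$ is injective \cite{MH}. Hence $B/J$ embeds in
$\Aut(\Pi)$. Choose a torsion free characteristic subgroup $N=\pi_1S$ of finite
index in $\Pi$. The restriction map $\Aut(\Pi)\to\Aut(N)$ is injective, since
an automorphism is determined by its boundary values. We may therefore write
$$B/J=\Gamma_H,\qquad K_xK_y/J=\Gamma_P$$
for subgroups $P<H<\MCG(S)$.

The group $H$ consists of lifts of mapping classes to the branched cover
$S\to\Sigma$. It maps onto $\MCG^+(\Sigma,x)$ with finite kernel, and $P$ is
the preimage of the point pushing subgroup $\pi_1\Sigma$. That subgroup
contains pseudo-Anosov classes \cite{Kra}, whose lifts are pseudo-Anosov, so
$P$ and $H$ are irreducible. By Corollary~\ref{CorollaryFibers} and the
finiteness of $\Rad\MCG(\Sigma)$, the radical of $\MCG^+(\Sigma,x)$ is
$\pi_1\Sigma$. Theorem~\ref{TheoremRadical}(3) then gives $\Rad H=P$.

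Finally, conjugation by $\tau$ is an automorphism of both $\Gamma_H$ and
$\Gamma_P$. It takes $N$ to a finite index subgroup of $K_x/J$, whose image in
$P$ is infinite. It is therefore not fiber respecting.
\end{proof}

\end{document}
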